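\documentclass[12pt, a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Le}{\mathrm{Le}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}

\title{Reaction-diffusion systems with loss in a cylinder beyond the KPP case: existence of two flames and the quenching threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the thermo-diffusive combustion system in a cylinder, with a shear flow and with heat losses inside the domain or through its wall. The existing theory of its traveling fronts rests on a KPP hypothesis. Here we treat ignition and Arrhenius reactions, for losses of any strength, cold walls included. For every Lewis number and every dimension, we prove that at least two fronts exist when the reaction is fast and the heat release exceeds a constant which does not depend on the tube, the flow or the loss. For a unit Lewis number the condition on the heat release is optimal, and for Arrhenius kinetics in a two-dimensional channel with Robin conditions it is not needed. In the absence of flow, we also find the exact reaction rate below which no heat release can sustain a flame. All the fronts come from one topological principle: if a burner cannot hold a steady flame at some speed, then there are free flames on both sides of that speed.
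\end{abstract}

\section{Introduction and main results}\label{sec:intro}

\subsection*{The model and its background}

Let $\Omega=\R_x\times\omega_y\subset\R^d$, where $d\geq2$ and $\omega$ is a smooth bounded domain. The temperature $T$ and the fuel concentration $Y$ of a premixed flame in the tube $\Omega$ are governed by
\begin{equation}\label{sys}
\left\{
\begin{array}{l}
T_t+u(y)T_x=\Delta T+\Lambda f(T)Y-h(y)T,\vspace{3pt}\\
Y_t+u(y)Y_x=\Le^{-1}\Delta Y-\Lambda Q^{-1}f(T)Y,
\end{array}
\right.
\end{equation}
with the boundary conditions
\begin{equation}\label{bc}
\partial_nT+qT=0,\qquad \partial_nY=0\qquad\mbox{on }\partial\Omega .
\end{equation}
Here $u$ is a shear flow, $h$ is the loss inside the tube and $q\in[0,+\infty]$ is the loss through its wall. The value $q=+\infty$ stands for a cold wall, on which $T=0$. The positive parameters $\Le$, $\Lambda$ and $Q$ are the Lewis number, the reaction rate and the heat release.

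When $f$ is of the KPP type, the traveling fronts of this system have been constructed by Berestycki, Hamel, Kiselev and Ryzhik \cite{BHKR} and by Hamel and Ryzhik \cite{HR} for a loss on the wall, and by Giletti \cite{G1} for a loss inside the tube. The two settings are linked in \cite{G2}. In these works the fresh mixture is linearly unstable, and the linearized problem ahead of the front provides both the speeds and the sub- and super-solutions.

For the usual reactions of combustion theory $f'(0)=0$, so that the fresh mixture is stable and this method is not available. The expected picture is also different \cite{W}. There should be no flame when the tube is narrower than a quenching distance, and otherwise a fast flame and a slow one. In dimension $1$, with a small volumetric loss, rigorous results of this kind are due to Giovangigli \cite{Gio} and Roques \cite{Ro}. In a channel with conducting walls, the flames have been studied numerically and asymptotically, for instance by Daou and Matalon \cite{DM}. Rigorous multi-dimensional results concern the adiabatic case with $\Le=1$, which reduces to a single equation \cite{BLL}, perturbations of that case \cite{Du}, or flames attached to a burner \cite{Si}; see also \cite[Remark~1]{G1}. As far as we know, the existence of a freely propagating ignition or Arrhenius flame in a tube with cold walls has remained open, even for $\Le=1$.

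\subsection*{Assumptions, notations and known results}

The functions $u$ and $h$ are H\"older continuous in $\overline\omega$, with $\int_\omega u=0$ and $h\geq0$. Some loss is always present: $h\not\equiv0$ or $q>0$. The function $f$ is of class $C^1$ on $[0,+\infty)$ and, for some $\theta\geq0$ and $K>0$,
\begin{equation}\label{hypf}
f=0\mbox{ on }[0,\theta],\qquad f>0\mbox{ on }(\theta,+\infty),\qquad f'(0)=0,\qquad |f'|\leq K .
\end{equation}
This covers ignition reactions ($\theta>0$) and the Arrhenius law $f(T)=e^{-A/T}$ ($\theta=0$). We write $F(s)=\int_0^sf$, $D=\Le^{-1}$ and
$$\A_c=-\Delta-(c-u)\partial_x+h,\qquad \B_c=-D\Delta-(c-u)\partial_x .$$
A \emph{front} with speed $c>0$ is a solution of
\begin{equation}\label{front}
\A_cT=\Lambda f(T)Y,\qquad \B_cY=-\Lambda Q^{-1}f(T)Y\qquad\mbox{in }\Omega
\end{equation}
and (\ref{bc}), such that $T$ is positive and bounded, $0<Y<1$ and
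\begin{equation}\label{inf}
T(+\infty,\cdot)=0,\qquad Y(+\infty,\cdot)=1 .
\end{equation}
All limits in $x$ are uniform in $y$. By Lemma \ref{lem:apriori} below, fronts also satisfy the conditions $T_x(-\infty,\cdot)=Y_x(-\infty,\cdot)=0$ required in \cite{G1,G2}. We call $c_+$ and $c_-$ the supremum and the infimum of their speeds.

The loss is measured by the quadratic form
$$\E(w)=\int_\omega\big(|\nabla w|^2+hw^2\big)+q\int_{\partial\omega}w^2$$
on $H^1(\omega)$. If $q=+\infty$, the boundary term is dropped and $w\in H^1_0(\omega)$. Let $\mu$ and $\varphi$ be its principal eigenvalue and eigenfunction, and let $\mu_0$ and $\psi$ be the same objects with $\min(q,1)$ in place of $q$. Then $0<\mu_0\leq\mu$, and $\psi>0$ in $\overline\omega$.

For $Q>\theta$, let $g_Q(s)=f(s)(1-s/Q)$. We will use the following classical facts on the adiabatic equation.

\begin{theorem}[\cite{AW}]\label{th:AW}
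There is a speed $c_Q\in(0,2\sqrt K]$, nondecreasing with respect to $Q\in(\theta,+\infty)$, such that:

$(a)$ The equation $U''+c_QU'+g_Q(U)=0$ has a solution with $U'<0$, $U(-\infty)=Q$ and $U(+\infty)=0$. Moreover $U'/U\to-c_Q$ at $+\infty$, and $U'/(Q-U)$ has a negative limit at $-\infty$.

$(b)$ For any $m\in(\theta,Q)$ and any large enough $r$, the solution of $w_t=\Delta w+g_Q(w)$ in $\R^d$ with initial datum $m\mathbf 1_{B_r}$ tends to $Q$ as $t\to+\infty$, uniformly in $B_{c't}$, for every $c'\in(0,c_Q)$.
\end{theorem}
We also set $g_\infty=f$ and $c_\infty=\lim_{Q\to+\infty}c_Q$.

\subsection*{Main results}

There is no front if $\Lambda K\leq\mu$ (Lemma \ref{lem:apriori}). Our first result shows that a fast reaction overcomes any flow and any loss.

\begin{theorem}\label{th:main}
$(a)$ For every $\Le>0$ there is $Q^*$, depending only on $d$, $f$ and $\Le$, with the following property. For any $\omega$, $u$ and $h$, there is $\Lambda^*$ such that at least two fronts with different speeds exist whenever $Q\geq Q^*$ and $\Lambda\geq\Lambda^*$, whatever the value of $q$.

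$(b)$ Any given number $Q^*>\theta$ has this property if $\Le$ is close enough to $1$.

$(c)$ If $\Le=1$ and $Q>\theta$, then $c_+/\sqrt\Lambda\to c_Q$ as $\Lambda\to+\infty$. For any $\Le$, $c_+/\sqrt\Lambda\to c_\infty$ as $\min(\Lambda,Q)\to+\infty$.
\end{theorem}

The condition in $(b)$ is optimal, because $T<Q$ when $\Le=1$. The theorem has two physical readings. First, take $u=h=0$ and $q=+\infty$. The problem with unit rate in the section $L\omega$ is then the problem in $\omega$ with $\Lambda=L^2$. Hence, for $Q\geq Q^*$, flames travel in all wide tubes with cold walls, and in no narrow one. Second, take $\Lambda=Q$. The pair $(T,QY)$ then solves the system of \cite{G2}, with a fresh concentration equal to $Q$. Hence, for any Lewis number, tube, flow and loss, rich mixtures carry two flames and lean mixtures carry none.

Our second result locates the quenching threshold. The role of the linearized problem in the KPP theory is now played by the \emph{frozen equation}
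\begin{equation}\label{frozen}
\A_cv=\Lambda f(v)\ \mbox{ in }\Omega,\qquad \partial_nv+qv=0\ \mbox{ on }\partial\Omega .
\end{equation}
A weak sub-solution of (\ref{frozen}) is called \emph{admissible} if it is nonnegative, nonzero, bounded, globally Lipschitz, and tends to $0$ as $x\to+\infty$. Let $c^\dagger$ be the supremum of the speeds $c>0$ for which one exists, with $c^\dagger=0$ if there is none. Let also
$$\Lambda_*=\inf\left\{\frac{\E(w)}{2\int_\omega F(w)}\ :\ w\geq0,\ \int_\omega F(w)>0\right\}.$$
Neither number depends on $\Le$ or $Q$.

\begin{theorem}\label{th:sharp}
Let $\Le>0$ be arbitrary.

$(a)$ Every front has a speed $c\leq c^\dagger$. If $c^\dagger>\max u$, then at least two fronts exist for all large $Q$. Moreover $c_+\to c^\dagger$ and $\limsup c_-\leq\max u$ as $Q\to+\infty$.

$(b)$ Assume $u=0$. If $\Lambda\leq\Lambda_*$, there is no front for any $Q$. If $\Lambda>\Lambda_*$, then $c^\dagger>0$, so that at least two fronts exist for all large $Q$.
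\end{theorem}

In dimension $2$, the Arrhenius law requires no condition on $\Le$, on $Q$ or on the activation energy.

\begin{theorem}\label{th:2d}
Assume that $d=2$, $q<+\infty$, $\theta=0$ and
\begin{equation}\label{AR}
\limsup_{s\to0^+}\frac{F(s)}{sf(s)}<\frac12 .
\end{equation}
For all $\Le>0$ and $Q>0$, at least two fronts exist when $\Lambda$ is large enough. Moreover $c_+\to+\infty$ and $\limsup c_-\leq\max u$ as $\Lambda\to+\infty$.
\end{theorem}

Hypothesis (\ref{AR}) is a condition of Ambrosetti--Rabinowitz type at the origin. It holds for $f(s)=e^{-A/s}$, since then $F(s)\leq s^2f(s)/A$. It also holds when $f(s)\sim s^p$ with $p>1$.

The three theorems follow from one principle. Given $c>0$ and $b\geq0$, consider the \emph{burner problem}, in which an additional reaction acts in the left half of the tube:
\begin{equation}\label{burner}
\A_cT=R,\qquad \B_cY=-R/Q,\qquad R=\Lambda\big(f(T)+b\mathbf 1_{\{x<0\}}\big)Y .
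\end{equation}
A solution is required to be bounded, to lie in $W^{2,p}_{loc}(\overline\Omega)$ for all finite $p$, and to satisfy $T\geq0$, $0\leq Y\leq1$, (\ref{bc}) and (\ref{inf}). We say that \emph{flashback} occurs at the speed $c$ if (\ref{burner}) has no solution for some $b>0$.

\begin{theorem}\label{th:flash}
If flashback occurs at a speed $\overline c>0$, then there are a front with speed $c\geq\overline c$ and a front with speed $c\leq\overline c$.
\end{theorem}

Flashback at two different speeds thus gives two different fronts. Degree theory has long been used to construct flames \cite{BNS,BLL,Si}. With a loss, however, the fast and slow flames are expected to cancel each other in the degree. We therefore apply the degree to the burner problem, and we obtain the fronts from its loss of compactness.

\begin{remark}
Outside the setting of Theorem $\ref{th:2d}$, we do not know whether $Q^*$ can be taken close to $\theta$ when $\Le$ is far from $1$. We do not address the stability or the exact number of the fronts.
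\end{remark}

\subsubsection*{Plan of the paper}

Theorem \ref{th:flash} is proved in Section \ref{sec:flash}. Each later section establishes flashback in one regime. In Section \ref{sec:fast} we prove Theorem \ref{th:main}: a flame which is almost as fast as the planar one contains a hot region away from the wall, and this region would overtake it. In Section \ref{sec:sharp} we prove Theorem \ref{th:sharp}, by showing that the speeds of the frozen equation do not fill any interval. In Section \ref{sec:2d} we prove Theorem \ref{th:2d} by a weighted momentum identity.

\section{From flashback to traveling fronts}\label{sec:flash}

\subsection{Two useful lemmas}

Since $u$ has zero average, there is $\chi$ with $D\Delta\chi=-u$ in $\omega$ and $\partial_n\chi=0$ on $\partial\omega$. Let $c$ vary in a compact subset of $(0,+\infty)$. If $\lambda>0$ is small, then $4\lambda|\chi|\leq1$ and
\begin{equation}\label{super}
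\begin{array}{ll}
\A_c(e^{-\beta x}\psi)\geq\frac12\mu_0e^{-\beta x}\psi&\mbox{ for }|\beta|\leq2\lambda,\vspace{3pt}\\
\B_c\big(e^{-\beta x}(1+\beta\chi)\big)=\beta(c+O(\beta))e^{-\beta x}\geq\frac12c\beta e^{-\beta x}&\mbox{ for }0<\beta\leq2\lambda .
\end{array}
\end{equation}
The first inequality also holds with $\varphi$ in place of $\psi$, or with the drift reversed.

\begin{lemma}\label{lem:mp}
Let $J$ be a closed interval, possibly unbounded. Let $z$ be bounded from above in $J\times\overline\omega$ and nonpositive on $\partial J\times\overline\omega$. Then $z\leq0$ in each of the following cases:

$(a)$ $\A_cz\leq\mu_0z/4$ where $z>0$, and $\partial_nz+qz\leq0$ on the wall ($z\leq0$ there if $q=+\infty$);

$(b)$ $\B_cz\leq0$ where $z>0$, $\partial_nz\leq0$ on the wall, and $\limsup_{x\to+\infty}z\leq0$.
\end{lemma}
\textbf{Proof. }Otherwise a positive multiple of $\cosh(\lambda x)\psi$ in case $(a)$, or of $1+e^{-2\lambda x}(1+2\lambda\chi)$ in case $(b)$, touches $z$ from above. By (\ref{super}), this contradicts the strong maximum principle or the Hopf lemma. $\Box$
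\\

Fix $\eta>0$ such that $\Lambda|f'|\leq\mu_0/4$ on $[0,\eta]$. Let $(T,Y)$ solve (\ref{burner}), with $T\leq\eta$ for $x\geq a$, where $a\geq0$. Lemma \ref{lem:mp} and (\ref{super}) give
\begin{equation}\label{tail}
T+(1-Y)\leq Ce^{-\lambda(x-a)}\qquad\mbox{for }x\geq a .
\end{equation}
If $\gamma=c-\max u$ is positive, then $\A_c(e^{-\gamma x}\psi)\geq\mu_0e^{-\gamma x}\psi$. In that case we also get
\begin{equation}\label{steep}
T=O(e^{-\gamma x})\qquad\mbox{as }x\to+\infty .
\end{equation}

We will need estimates near the wall which do not depend on $q$. By flattening the wall and reflecting evenly, the local maximum principle holds up to the wall for sub-solutions with $\partial_nv\leq0$, with any $L^p$ norm, $p>0$, on its right-hand side. In the same way, the weak Harnack inequality holds up to the wall for nonnegative super-solutions with $\partial_nv\geq0$ (see \cite[Chapter~8]{GT}). This gives an estimate of Carleson type; compare \cite{BCN}.

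\begin{lemma}\label{lem:harnack}
Let $v\geq0$ satisfy $|\Delta v|\leq C_0(|\nabla v|+v)$ in $\Omega\cap\{x>a-1\}$, with $\partial_nv\leq0$ on the wall. Let $z$ and $z'$ be joined in $\overline\Omega\cap\{x\geq a\}$ by a path of length at most $\ell$, with $\mathrm{dist}(z',\partial\Omega)\geq1/\ell$. Then $v(z)\leq Cv(z')$, where $C$ depends only on $d$, $C_0$, $\ell$ and the local $C^2$ bounds of $\partial\omega$.
\end{lemma}
\textbf{Proof. }The interior Harnack inequality along chains of balls gives $v\leq C\,\mathrm{dist}(\cdot,\partial\Omega)^{-N}v(z')$ in a fixed neighborhood of $z$, for some $N$. We conclude by the local maximum principle with $p<1/N$. $\Box$

\subsection{A priori estimates}

\begin{lemma}\label{lem:apriori}
$(a)$ For any solution of $(\ref{burner})$, as $x\to-\infty$, the functions $T$, $\nabla T$ and $\nabla Y$ tend to $0$ and $Y$ tends to a constant. Moreover $\int_\Omega(R+T)\leq Cc$, with $C$ independent of $c$, $b$ and $\Lambda$.

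$(b)$ One has $\|T\|_\infty\leq C(c+b)$, where $C$ remains bounded when $c$ and $\Lambda$ do.

$(c)$ There is no front if $\Lambda K\leq\mu$. When $\Lambda$ remains bounded, the speeds of the fronts remain in a compact subset of $(0,+\infty)$.
\end{lemma}
\textbf{Proof. }Part $(a)$ follows the arguments of \cite{G1}. By elliptic estimates, $\nabla T$ and $\nabla Y$ are bounded and tend to $0$ at $+\infty$. Integrating the equation of $Y$ against $1$ and against $Y$ shows that $R\in L^1(\Omega)$ and $\nabla Y\in L^2(\Omega)$. Hence any limit of translates of $T$ toward $-\infty$ is a bounded solution of $\A_cT=0$, and it vanishes by Lemma~\ref{lem:mp}. Any such limit of $Y$ is a constant $Y_\infty$, which is determined by
$$\int_\Omega R=Qc|\omega|(1-Y_\infty).$$
Integrating the equation of $T$ against $\psi$ gives $\mu_0\int T\psi\leq\int R\psi$. This proves $(a)$. Part $(b)$ then follows from the local maximum principle, as $R\leq\Lambda KT+\Lambda b$. So far we have only used that $f$ is Lipschitz and that $0\leq f(s)\leq Ks$.

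Consider now a front. We have $\mu\int T\varphi=\int R\varphi<\Lambda K\int T\varphi$, which is the first claim of $(c)$. Suppose that $\gamma=c-\max u>2\sqrt{\Lambda K}$. The function $z=Te^{\gamma x/2}$ tends to $0$ at both ends by (\ref{steep}), and satisfies
$$\Delta z+(c-u-\gamma)z_x\geq(\gamma^2/4-\Lambda K)z>0,\qquad\partial_nz\leq0 .$$
It cannot reach a positive maximum, which is absurd. So $c$ is bounded from above. Finally $\|T\|_\infty>\eta$ by Lemma \ref{lem:mp}, and then $(b)$ bounds $c$ from below. $\Box$

\subsection{Proof of Theorem \ref{th:flash}}

Let $b$ be such that (\ref{burner}) has no solution with speed $\overline c$. By Lemma \ref{lem:apriori}$(c)$, we can choose $\widehat c$, larger or smaller than $\overline c$ as we wish, such that no front has speed $\widehat c$ for any rate $\Lambda'\in[0,\Lambda]$. Let $\Gamma$ be the polygonal path of parameters $(c,\Lambda')$ going from $(\widehat c,0)$ to $(\widehat c,\Lambda)$ and then to $(\overline c,\Lambda)$. It is enough to find a front at some point of $\Gamma$, since that point must lie on the second segment.

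Let $M$ exceed the bound of Lemma \ref{lem:apriori}$(b)$ along $\Gamma$, and set $\widetilde f(s)=f(\min(s_+,M))$. Let $\mathcal X$ be the Banach space of continuous functions $v$ on $\overline\Omega$ with $\|v\|=\sup e^{\lambda x}|v|<+\infty$. For $v\in\mathcal X$ and $(c,\Lambda')\in\Gamma$, the function
$$k=\Lambda'\big(\widetilde f(v)+b\mathbf 1_{\{x<0\}}\big)$$
satisfies $0\leq k\leq C\min(1,e^{-\lambda x})$. By (\ref{super}), the Neumann problem $\B_cY+kY/Q=0$ has a solution between $\max(0,1-C'e^{-\lambda x}(1+\lambda\chi))$ and $1$. Likewise, $\A_cT=kY$ has a solution between $0$ and $C'\psi$ which satisfies (\ref{bc}). By Lemma \ref{lem:mp}, $Y$ is the only bounded solution with limit $1$ at $+\infty$, and $T$ is the only bounded solution. We set $\mathcal F(v,c,\Lambda')=T$.

Let $v$ stay in a bounded subset of $\mathcal X$. Since $f'(0)=0$, for each $\varepsilon>0$ we have $k\leq\varepsilon e^{-\lambda x}+C_\varepsilon e^{-2\lambda x}$. Therefore
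$$0\leq T\leq C\min\big(1,\ \varepsilon e^{-\lambda x}+C_\varepsilon e^{-2\lambda x}\big),$$
and $e^{\lambda x}T\to0$ as $|x|\to+\infty$, uniformly with respect to $v$ and the parameters. With local elliptic estimates, this shows that $\mathcal F:\mathcal X\times\Gamma\to\mathcal X$ is compact. It is continuous by the uniqueness of $Y$ and $T$. Lemma \ref{lem:apriori}$(b)$ applies to $\widetilde f$, so that fixed points are less than $M$ and solve (\ref{burner}) with rate $\Lambda'$.

The map $\mathcal F$ vanishes at the beginning of $\Gamma$ and has no fixed point at its end. By the Leray--Schauder theorem \cite[Theorem~11.6]{GT}, there are fixed points $T_j$, with parameters on $\Gamma$, such that $\|T_j\|\to+\infty$. Let $a_j$ be the least $a\geq0$ such that $T_j\leq\eta$ for $x\geq a$. By (\ref{tail}), $\|T_j\|\leq Ce^{\lambda a_j}$, whence $a_j\to+\infty$.

A subsequence of $(T_j,Y_j)(\cdot+a_j,\cdot)$ thus converges in $C^1_{loc}(\overline\Omega)$ to a bounded solution $(T,Y)$ of (\ref{front}) and (\ref{bc}), with parameters on $\Gamma$. It satisfies $\max T(0,\cdot)=\eta$, and (\ref{inf}) follows from (\ref{tail}). If $Y$ were identically $1$, then $\A_cT=0$ and $T$ would vanish. The strong maximum principle now gives $T>0$ and $0<Y<1$, so that $(T,Y)$ is a front. $\Box$

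\subsection{Exponential bounds at the leading edge}\label{sec:edge}

In Sections \ref{sec:fast} and \ref{sec:sharp} we argue by contradiction, on a sequence $(T_k,Y_k)$ of solutions of burner problems with $b_k=\sqrt{Q_k}$. The data $f$, $\Lambda$ and $c$ are fixed. The sections $\omega_k$ are uniformly $C^2$, the coefficients $q_k$ are arbitrary, the sequences $u_k$, $h_k$, $D_k$, $1/D_k$ and $1/Q_k$ are bounded, and $c-\max u_k\geq\gamma_0>0$.

Fix $\eta_0>0$ and $\beta>0$ such that $\Lambda f(s)\leq\gamma_0^2s/8$ on $[0,\eta_0]$ and $4\beta\max(1,D_k)\leq\gamma_0$. We translate each solution so that $\{x\geq0\}$ is the largest half-cylinder which avoids the burner and on which $T_k\leq\eta_0$. The burner then occupies $\{x<\xi_k\}$ with $\xi_k\leq0$, and $\max T_k(0,\cdot)=\eta_0$ if $\xi_k<0$.

\begin{lemma}\label{lem:edge}
One has $T_k\leq\eta_0e^{-\gamma_0x/2}$ for $x\geq0$, and $Z_k:=1-Y_k\leq Ce^{-\beta x}$ everywhere. If $Q_k\to+\infty$, then $\xi_k\to-\infty$ and, on each set $\{x\geq-X\}$, the sequence $T_k$ is bounded and $Y_k\to1$ uniformly.
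\end{lemma}
\textbf{Proof. }As in the proof of Lemma \ref{lem:apriori}, the function $T_ke^{\gamma_0x/2}$ tends to $0$ at $+\infty$ and has no positive maximum in $\{x>0\}$. This is the first bound. The second one follows from Lemma \ref{lem:mp}$(b)$ in $\{x\geq0\}$, because $\B_ce^{-\beta x}\geq\frac12\beta\gamma_0e^{-\beta x}$.

Let $Q_k\to+\infty$. Lemma \ref{lem:harnack}, applied to $T_k+b_k$, gives $T_k\leq C_Xb_k$ for $x\geq-X$. On this set, we deduce that $\B_cZ_k\leq C_XQ_k^{-1/2}e^{-\beta x}$, and then
$$Z_k\leq e^{-\beta(x+X)}+C_XQ_k^{-1/2}e^{-\beta x}.$$
As $X$ is arbitrary, $Y_k\to1$ as claimed. Suppose that $\xi_k\geq-X$ along a subsequence. Then $\A_cT_k\geq\Lambda b_k/2$ for $-X-1<x<-X$, so that $T_k\to+\infty$ on a ball of fixed radius. Since $\A_cT_k\geq0$ everywhere, the weak Harnack inequality contradicts $T_k(0,\cdot)\leq\eta_0$. Hence $\xi_k\to-\infty$, and Lemma \ref{lem:harnack} applies to $T_k$ itself. $\Box$

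\section{Existence of fronts for a fast reaction}\label{sec:fast}

Dilating the space by $\sqrt\Lambda$ reduces the problem to $\Lambda=1$. The data $\omega$, $c$, $u$, $h$, $q$ become $\sqrt\Lambda\,\omega$, $c/\sqrt\Lambda$, $u/\sqrt\Lambda$, $h/\Lambda$, $q/\sqrt\Lambda$. We call a section \emph{$\delta$-flat} if, in the ball of radius $1/\delta$ around any of its boundary points, it is the epigraph of a function of $C^2$ norm at most $\delta$. For any $\delta>0$, the section $\sqrt\Lambda\,\omega$ is $\delta$-flat when $\Lambda$ is large.

In this section we fix $Q_0\in(\theta,+\infty]$ and $D_0>0$, with $D_0=1$ if $Q_0<+\infty$. We write $g=g_{Q_0}$ and $c_0=c_{Q_0}$.

\begin{proposition}\label{prop:fast}
There is $c_1\in(0,c_0)$ with the following property. For each $c\in(c_1,c_0)$ there is $\delta>0$ such that $(\ref{burner})$ has no solution with $\Lambda=1$ and $b=\sqrt Q$, whenever $\omega$ is $\delta$-flat and
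$$|D-D_0|+|Q^{-1}-Q_0^{-1}|+\|u\|_\infty+\|h\|_\infty\leq\delta .$$
\end{proposition}

\subsection{Two lemmas on the adiabatic equation}

The first lemma provides a barrier, slower than $c_0$, for temperatures which stay away from $Q_0$.

\begin{lemma}\label{lem:V}
For each $M\in(0,Q_0)$ there are $c_M<c_0$, $\kappa_M>0$ and a positive function $V$ on $[0,+\infty)$ such that
$$V(0)=M,\qquad \kappa_MV\leq-V'\leq c_MV,\qquad V''+c_MV'+g(V)\leq0 .$$
If $Q_0<+\infty$ and $\eta_0\in(0,Q_0)$ is fixed, the point $\ell_M$ where $V=\eta_0$ satisfies $\ell_M=O(|\ln(Q_0-M)|)$ as $M\to Q_0$.
\end{lemma}
\textbf{Proof. }We first find a positive function $p_0$ on $(0,Q_0)$ such that
\begin{equation}\label{p0}
p_0'+g/p_0=c_0,\qquad c_0s/2\leq p_0(s)\leq c_0s\ \mbox{ near }0 .
\end{equation}
For finite $Q$, let $p_Q=-U'\circ U^{-1}$, with $U$ as in Theorem \ref{th:AW}. If $Q_0<+\infty$ we take $p_0=p_{Q_0}$.

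If $Q_0=+\infty$, note that $p_Q(s)\leq c_Qs$, with equality on $[0,\theta]$. Moreover $p_Q(s)>c_Qs/2$ on any interval $(0,s_1)$ where $f(s)<c_Q^2s/4$, since at a first contact point we would have $p_Q'>c_Q/2$. As $(p_Q^2/2)'=c_Qp_Q-g_Q$, a subsequence converges locally uniformly, when $Q\to+\infty$, to a nonnegative solution of $(p_0^2/2)'=c_0p_0-f$. It cannot vanish where $f>0$, and so it satisfies (\ref{p0}).

Since $sg/p_0^2\to0$ as $s\to0$, there is $N>0$ such that $2sg/p_0^2\leq\frac12+Ns$ on $(0,M]$. Let $p=p_0-\varepsilon se^{Ns}$, with $\varepsilon>0$ so small that $p\geq p_0/2$ on $(0,M]$. On this interval,
$$p'+\frac gp\leq c_0-\varepsilon e^{Ns}\Big(1+Ns-\frac{2sg}{p_0^2}\Big)\leq c_0-\frac\varepsilon2=:c_M .$$
In particular $\kappa_Ms\leq p(s)\leq c_Ms$ for some $\kappa_M>0$. The solution of $V'=-p(V)$, $V(0)=M$, has the required properties. Finally $\ell_M\leq2\int_{\eta_0}^Mds/p_0$, and the last claim follows from Theorem \ref{th:AW}$(a)$. $\Box$
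\\

The second lemma is a local form of spreading. We denote by $e_x$ and $e_1$ the unit vectors of the $x$ and $y_1$ axes.

\begin{lemma}\label{lem:spread}
There are $m\in(0,Q_0)$ and $r>0$ such that, for each $c'\in(0,c_0)$, one can find $\tau,L,\varepsilon>0$ with the following property. Let $0\leq c\leq c_0$, and let $T\geq0$ satisfy $\Delta T+cT_x+g(T)\leq\varepsilon$ in $B_L(z)$ and $T\geq m$ in $B_r(z)$. Then $T\geq m$ in $B_{r+c'\tau}(z-c\tau e_x)$.
\end{lemma}
\textbf{Proof. }Extend $g$ by $0$ on $(-\infty,0)$, and let $w$ solve $w_t=\Delta w+g(w)$ in $\R^d$ with datum $m\mathbf 1_{B_r}$. We claim that $m$ and $r$ can be chosen so that, for each $c'<c_0$, we have $w(\tau,\cdot)>m$ in $\overline B_{r+c'\tau}$ for large $\tau$.

For finite $Q_0$ this is Theorem \ref{th:AW}$(b)$. For $Q_0=+\infty$, take $m=\theta+1$ and the radius $r$ associated with $Q=\theta+2$. As $f\geq g_{\theta+2}$, the function $w$ eventually exceeds $m$ on arbitrarily large balls. It can then be compared with the equation for $g_Q$, where $Q\geq\theta+2$ and $c_Q>c'$. This proves the claim.

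By continuous dependence, the same strict inequality at time $\tau$ holds for the solution of $w_t=\Delta w+g(w)-\varepsilon$ in $B_{L'}$ with the same datum and zero boundary values, if $L'$ is large and $\varepsilon$ is small. With $L>L'+c_0\tau$, the function $T(z+\cdot-cte_x)$ is a super-solution of that problem. $\Box$

\subsection{Proof of Proposition \ref{prop:fast}}

We take $\gamma_0=c_0/2$ and $\eta_0<m$ in Section \ref{sec:edge}. We set $c_1=\max(c_M,c_0/2)$, where $M\in(\eta_0,Q_0)$ will be fixed at the end of the proof. Let $c\in(c_1,c_0)$, and suppose that there are solutions $(T_k,Y_k)$ in cylinders $\Omega_k$ along a sequence $\delta_k\to0$. We translate them as in Section \ref{sec:edge}. Constants denoted by $C$ depend neither on $M$, nor on $c$, nor on the sequence.

\subsubsection*{The loss of enthalpy}

Assume first that $Q_0<+\infty$, and let $\mathcal L_k=-\Delta-(c-u_k)\partial_x$. By Lemma \ref{lem:edge}, the Neumann problem $\mathcal L_kP_k=(c-u_k)Z_k$ has a solution with $0\leq P_k\leq Ce^{-\beta x}$. Elliptic estimates give $|P_{k,x}|\leq Ce^{-\beta x}$. Define
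$$E_k=D_kZ_k+(D_k-1)P_{k,x}-T_k/Q_k .$$
Since $\mathcal L_k(D_kZ_k)=R_k/Q_k+(1-D_k)(c-u_k)Z_{k,x}$, we find
$$\mathcal L_kE_k=h_kT_k/Q_k\geq0\ \mbox{ in }\Omega_k,\qquad \partial_nE_k\geq0\ \mbox{ on }\partial\Omega_k .$$
For each $k$, the function $E_ke^{\beta x}$ is bounded. Comparing $-E_k$ with multiples of $1+e^{-2\beta x}$, as in Lemma \ref{lem:mp}, we obtain $E_k\geq0$. Furthermore,
$$Y_k+E_k+T_k/Q_k=1+(D_k-1)(Z_k+P_{k,x}),$$
and $D_k\to1$.

If $Q_0=+\infty$, we set $E_k=0$ and use Lemma \ref{lem:edge}. In both cases, for each $X$, the sequence $T_k$ is bounded in $\{x\geq-X\}$, and
\begin{equation}\label{enth}
0\leq E_k\leq Ce^{-\beta x},\qquad Y_k+E_k+T_k/Q_0\to1\ \mbox{ uniformly in }\{x\geq-X\}.
\end{equation}

\subsubsection*{There is no hot region far from the wall}

Take any point of $\overline\omega_k$ as the origin of the variable $y$. After a rotation, every compact subset of $\Pi=\{y_1>0\}\subset\R^d$ lies in $\Omega_k$ for large $k$. A subsequence of $(T_k,Y_k,E_k)$ converges in $C^1_{loc}(\Pi)$ to a limit $(T,Y,E)$. It satisfies $T\leq\eta_0$ for $x\geq0$, and
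\begin{equation}\label{limit}
Y+E+T/Q_0=1,\qquad\Delta E+cE_x=0,\qquad\Delta T+cT_x+g(T)\leq CE .
\end{equation}
We call a point $z$ \emph{hot} if $T\geq m$ in $B_r(z)$. We claim that for each $N\geq2$ there is $s_0$, independent of $M$, $c$ and the sequence, such that
\begin{equation}\label{nohot}
\mbox{no point of }W=\{y_1\geq s_0,\ x\geq-Ny_1\}\mbox{ is hot.}
\end{equation}

For $0<\alpha\leq\beta$ we have $E\leq\min(1,Ce^{-\beta x})\leq Ce^{-\alpha x}$. Let $\kappa=\sqrt{\alpha(\gamma_0-\alpha)}$. The function $E-Ce^{-\alpha x-\kappa y_1}$ is bounded from above, and its upper limit on $\partial\Pi$ is nonpositive. Evaluated at $(x-ct,y)$, it is a sub-solution of the heat equation in $\Pi$ for all $t\in\R$. Bounded solutions of the Dirichlet heat equation in a half-space tend to $0$, so this function is nonpositive. Choosing $\alpha$ so small that $\kappa\geq(2N+2)\alpha$, we get
\begin{equation}\label{wedge}
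E\leq Ce^{-\alpha y_1}\qquad\mbox{for }x\geq-(2N+1)y_1 .
\end{equation}

Apply Lemma \ref{lem:spread} with $c'=c_0/2$. If $s_0$ is large, then (\ref{limit}) and (\ref{wedge}) give its differential inequality in $B_L(z)$ for every $z\in W$. Hence, if $z\in W$ is hot, so is the point $z+\tau(c_0e_1/2-ce_x)$, which again lies in $W$. By iteration, $W$ contains hot points with $y_1$ arbitrarily large.

We now apply Lemma \ref{lem:spread} with some $c'\in(c,c_0)$, and with the corresponding new constants. It shows that if $z\in W$ is hot and $y_1$ is large enough, then $z+(c'-c)\tau e_x$ is hot. After finitely many steps we reach a hot point with $x>0$, although $T\leq\eta_0<m$ there. This proves (\ref{nohot}). When $Q_0=+\infty$ we have $E=0$, and the same proof excludes hot points from the whole set $\{y_1\geq s_0\}$.

As a first consequence, $\xi_k\to-\infty$. For $Q_0=+\infty$ this is part of Lemma \ref{lem:edge}. If $Q_0<+\infty$ and $\xi_k\geq-X$ along a subsequence, then $\Delta Y+cY_x\geq Q_0^{-1/2}Y$ in $\Pi\cap\{x<-X\}$. Since $Y\leq1$, comparison on large balls gives $Y\to0$ as $\min(-x,y_1)\to+\infty$. By (\ref{limit}) and (\ref{wedge}), the point $s(e_1-e_x)$ is then hot for large $s$, which contradicts (\ref{nohot}).

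\subsubsection*{The temperature reaches $M$ near the leading edge}

We now know that $\max T_k(0,\cdot)=\eta_0$. For large $k$ we have $c-\max u_k>c_M$, so that $T_k=o(V)$ as $x\to+\infty$, by (\ref{steep}) and Lemma \ref{lem:V}. Let $a_k$ be the least $a$ such that
$$T_k(x,y)\leq V(x-a)\qquad\mbox{for all }x\geq a,\ y\in\overline\omega_k .$$
Then $a_k\geq-\ell_M$, and equality holds at some point $z_k$. By (\ref{enth}), in $\{x>a_k\}$ we have
$$\mathcal L_kT_k\leq g(T_k)+o(1)T_k,\qquad \mathcal L_kV\geq g(V)+(c-\max u_k-c_M)\kappa_MV,$$
where $V$ stands for $V(x-a_k)$. If $z_k$ were in $\{x>a_k\}$, then $\mathcal L_k(V-T_k)$ would be positive near $z_k$, for large $k$. Since $\partial_n(V-T_k)\geq0$, this would contradict the strong maximum principle or the Hopf lemma. Therefore
$$z_k=(a_k,y^k),\qquad T_k(z_k)=M,\qquad -\ell_M\leq a_k<0 .$$

\subsubsection*{End of the proof}

We pass to the limit as above, with $y^k$ as the origin and $a_k\to a\in[-\ell_M,0]$. Let $z(s)=ae_x+se_1$.

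If $Q_0=+\infty$, Lemma \ref{lem:harnack} gives $T(z(1))\geq M/C$. By the Harnack inequality, $z(s_0)$ is hot if $M$ has been fixed large enough. This is a contradiction.

If $Q_0<+\infty$, then $(Y_k+E_k)(z_k)\to1-M/Q_0$. The functions $Y_k$ and $E_k$ are nonnegative super-solutions, with nonnegative normal derivatives, of linear equations whose coefficients near $z_k$ are bounded independently of $M$. Their limits solve such equations in $\Pi$. We apply to each of them the weak Harnack inequality up to the wall near $z_k$, and then the Harnack inequality along a chain of balls in $\Pi$. This gives
$$1-T/Q_0=Y+E\leq Ce^{Cs}(Q_0-M)\qquad\mbox{in }B_r(z(s)),\ s\geq r+1 .$$
Take $s=|\ln(Q_0-M)|/(2C)$. By Lemma \ref{lem:V}, $\ell_M\leq Ns$ for some $N\geq2$ independent of $M$. If $M$ has been fixed close enough to $Q_0$, then $z(s)$ is hot and $s\geq s_0$. This contradicts (\ref{nohot}). $\Box$

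\subsection{Proof of Theorem \ref{th:main}}

For $(a)$, apply Proposition \ref{prop:fast} with $Q_0=+\infty$ and $D_0=\Le^{-1}$ to two speeds in $(c_1,c_0)$. After the dilation, flashback occurs at both speeds as soon as $Q\geq Q^*$ and $\Lambda\geq\Lambda^*$, where $Q^*$ depends only on $d$, $f$ and $\Le$. Theorem \ref{th:flash} gives the two fronts.

For $(b)$, do the same with $D_0=1$ and each $Q_0\in[Q^*,+\infty]$. Then cover the compact interval $[0,1/Q^*]$ by finitely many of the resulting neighborhoods of $1/Q_0$.

For $(c)$, let $Q_0=Q$ in the first case and $Q_0=+\infty$ in the second. The speed in Proposition \ref{prop:fast} can be taken arbitrarily close to $c_0$, so that $\liminf c_+/\sqrt\Lambda\geq c_0$. Conversely, any front satisfies $Y\leq1-T/Q_0$; for $\Le=1$ this follows from Lemma \ref{lem:mp}$(b)$. Hence $\max T<Q_0$ and $f(T)Y\leq g(T)$. Suppose that $c-\max u\geq c_0$ after the dilation, and take $M\in(\max T,Q_0)$. Sliding $V$ as above produces a point where $T=M$, which is absurd. Thus $c_+\leq c_0\sqrt\Lambda+\max u$ in the original variables. $\Box$

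\section{The exact quenching threshold}\label{sec:sharp}

Here all the data except $Q$ are fixed. A \emph{frozen front} is a positive solution of (\ref{frozen}), possibly unbounded, which tends to $0$ as $x\to+\infty$. We write $z\gg0$ on a set if $z\geq\kappa\varphi$ there for some $\kappa>0$. Lemma \ref{lem:mp}$(a)$ and the strong maximum principle remain valid for Lipschitz weak sub-solutions. Our tools are the moving plane and sliding methods of Berestycki and Nirenberg \cite{BN}.

\subsection{Monotonicity of the frozen fronts}

\begin{lemma}\label{lem:mono}
A frozen front with speed $c>\max u$ satisfies $v_x<0$ in $\Omega$.
\end{lemma}
\textbf{Proof. }We first consider large $x$, by an argument used in \cite{G1}. Fix $y_0\in\omega$, let $x_j\to+\infty$ and set $v_j=v(\cdot+x_j,\cdot)/v(x_j,y_0)$. By Lemma \ref{lem:harnack} and elliptic estimates, $v_j\to z$ and $v_{j,x}\to z_x$ in $C^1_{loc}(\overline\Omega)$ along a subsequence. Here $\A_cz=0$, $z\gg0$ on compact sets, and $z\leq Ce^{-\lambda x}$ for $x\geq0$ by Lemma \ref{lem:mp}. The quotients $v_{j,x}/v_j$ therefore converge locally uniformly in $\overline\Omega$, and
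$$\ell=\limsup_{x\to+\infty}\ \sup_{y\in\omega}\frac{v_x}{v}$$
is finite. For a suitable sequence $x_j$, the function $z_x/z$ attains its maximum $\ell$. The strong maximum principle and the Hopf lemma give $z_x\equiv\ell z$. As $z$ decays, $\ell<0$.

Let $a$ be the infimum of the numbers $s$ such that $v_x<0$ in $(s,+\infty)\times\omega$, and suppose that $a>-\infty$. For $x\geq s\geq a$, let $v^s(x,y)=v(2s-x,y)$ and $z_s=v^s-v$. With $\widetilde\A=-\Delta+(c-u)\partial_x+h$, we have
$$\widetilde\A z_s-\Lambda\big(f(v^s)-f(v)\big)=-2(c-u)v_x>0\qquad\mbox{for }x>s .$$
Let $v\leq\eta$ for $x\geq X$. Lemma \ref{lem:mp}$(a)$ holds for $\widetilde\A$, and shows that $z_s\geq0$ when $s\geq X$.

Suppose that $z_{s_1}\geq0$ for some $s_1\in(a,X]$, and fix a small $\varepsilon>0$. Then $z_{s_1}\gg0$ for $s_1+\varepsilon\leq x\leq X+1$, so that $z_s\geq0$ on this set when $s$ is slightly less than $s_1$. The inequality extends to $x\geq X+1$ by Lemma \ref{lem:mp}, and to $s\leq x\leq s_1+\varepsilon$ by the maximum principle in narrow domains. By continuation, $z_a\geq0$.

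Now $(\widetilde\A+\Lambda K)z_a>0$, and $z_a\gg0$ on $\{x=a+1\}$. For large $N$, the function $(e^{N(x-a)}-1)\varphi$ is a sub-solution of $\widetilde\A+\Lambda K$. A small multiple of it thus lies below $z_a$ for $a\leq x\leq a+1$, and $-v_x\gg0$ on $\{x=a\}$. Since $v_x/\varphi$ is continuous in $\overline\Omega$, this contradicts the definition of $a$. $\Box$

\subsection{The speeds of the frozen fronts}

\begin{lemma}\label{lem:slide}
Let $w$ be a frozen front with speed $c'>\max u$, and let $v$ be an admissible sub-solution with speed $c>c'$. For every $X\in\R$, some translate of $v$ lies below $w$ on $\{x=X\}$, but not in the whole of $\{x\leq X\}$.
\end{lemma}
\textbf{Proof. }Suppose that this fails for some $X$, and write $v_s=v(\cdot+s,\cdot)$. By Lemma \ref{lem:mono}, $\A_cw>\Lambda f(w)$. By Lemma \ref{lem:mp}, $v\leq Ce^{-\lambda x}\varphi$. For large $s$ we thus have $v_s\leq w$ on $\{x=X\}$. This extends to the left by assumption, and to the right by Lemma \ref{lem:mp}.

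Since $w(+\infty,\cdot)=0$ and $v\not\equiv0$, there is a least $s$ such that $v_s\leq w$ in $\Omega$. Choose $X'>X$ such that $v_{s-1}\leq\eta$ for $x\geq X'$. By the strong maximum principle and the Hopf lemma, $w-v_s\gg0$ for $X-1\leq x\leq X'$. As $w_x/\varphi$ is locally bounded, we get $v_s\leq w(\cdot+\tau,\cdot)$ on this set for small $\tau>0$. Hence $v_{s-\tau}\leq w$ for $X\leq x\leq X'$. As before, this extends to $\Omega$, which contradicts the choice of $s$. $\Box$

\begin{lemma}\label{lem:gap}
The speeds for which no frozen front exists are dense in $(\max u,c^\dagger)$.
\end{lemma}
\textbf{Proof. }We first show that a frozen front $w$ with speed in this interval is bounded. Otherwise, Lemmas \ref{lem:mono} and \ref{lem:harnack} and the Hopf lemma give $w/\varphi\to+\infty$ uniformly as $x\to-\infty$. An admissible sub-solution with a larger speed is at most $C\varphi$. All its translates then lie below $w$ in a fixed set $\{x\leq X\}$, which contradicts Lemma \ref{lem:slide}.

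Suppose now that the speeds of the frozen fronts fill a subinterval. Take $c$ in its interior, and frozen fronts $w_j$ with speeds $c_j<c$, $c_j\to c$, normalized by $\max w_j(0,\cdot)=\eta$. By Lemmas \ref{lem:mp} and \ref{lem:harnack}, a subsequence converges locally uniformly to a frozen front $v$ with speed $c$. It is bounded and decreasing, so it is admissible, and $v_\infty=v(-\infty,\cdot)$ solves (\ref{frozen}).

Let $\nu$ and $\phi$ be the principal eigenvalue and eigenfunction of $-\Delta_y+h-\Lambda f'(v_\infty)$, with the boundary condition of (\ref{frozen}). We claim that $\nu\geq0$. Indeed, since $(c-u)v_x<0$, the positive function $I(x)=\int_\omega(v_\infty-v)\phi$ satisfies $I''\leq(\nu+o(1))I$ as $x\to-\infty$. No positive function does so if $\nu<0$.

Let $\gamma=c-\max u$. Choose $\varepsilon>0$ such that $\Lambda f'$ varies by at most $\gamma^2/8$ on any subinterval of $[0,\max v_\infty]$ of length $\varepsilon$. By monotonicity, there are $X$ and $j$ such that $w_j\geq v_\infty-\varepsilon$ for $x\leq X$. Let $v_s$ be any translate of $v$ with $v_s\leq w_j$ on $\{x=X\}$. In $\{x\leq X\}$, the functions $z=v_s-w_j$ and $\Phi=e^{-\gamma x/2}\phi$ satisfy
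$$\A_cz\leq\big(\Lambda f'(v_\infty)+\gamma^2/8\big)z\ \mbox{ where }z>0,\qquad \A_c\Phi\geq\big(\Lambda f'(v_\infty)+\gamma^2/4\big)\Phi .$$
Since $z\leq v_\infty\leq C\phi$, we have $\limsup_{x\to-\infty}z/\Phi\leq0$. By the strong maximum principle and the Hopf lemma, $z/\Phi$ has no positive maximum. Thus $z\leq0$ in $\{x\leq X\}$, which again contradicts Lemma \ref{lem:slide}. $\Box$

\subsection{Proof of Theorem \ref{th:sharp}}

The temperature of a front is an admissible sub-solution, so that $c\leq c^\dagger$. Let $c\in(\max u,c^\dagger)$ be a speed with no frozen front. Flashback occurs at this speed for all large $Q$. Otherwise, by Lemma \ref{lem:edge}, a sequence of solutions of (\ref{burner}) with $Q_k\to+\infty$ and $b_k=\sqrt{Q_k}$ would converge to a frozen front. Part $(a)$ now follows from Lemma \ref{lem:gap} and Theorem \ref{th:flash}.

Assume that $u=0$ and $\Lambda>\Lambda_*$. We use the weighted energy which is classical for scalar fronts in cylinders; see \cite{MN}. Let $\widetilde F(s)=\int_0^{s_+}\min(f,M)$. For large $M$, there is $w\geq0$ with $\E(w)<2\Lambda\int_\omega\widetilde F(w)$. Consider
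$$\int_{-L}^Le^{cx}\left[\frac12\int_\omega v_x^2+\frac12\E(v(x,\cdot))-\Lambda\int_\omega\widetilde F(v)\right]dx$$
on the functions which vanish at $x=\pm L$. This functional is coercive. It is negative at $\min(1,L-|x|)w$ if $L$ is large and then $c>0$ is small. A minimizer is therefore nonzero. It is nonnegative by the maximum principle, and Lipschitz by odd reflection across $x=\pm L$ and elliptic estimates. Its extension by $0$ is an admissible sub-solution, so that $c^\dagger>0$.

Conversely, assume that $u=0$ and that a front $(T,Y)$ exists. Let
$$v(x,y)=\sup_{x'\geq x}T(x',y).$$
As a supremum of translates of $T$, this is a Lipschitz weak sub-solution of (\ref{frozen}). It is nonincreasing in $x$, and it decays exponentially at $+\infty$ together with its gradient. Since $T/\varphi\to0$ as $x\to-\infty$, it is equal to a function $w(y)$ when $-x$ is large.

We test the inequality satisfied by $v$ with the nonnegative function
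$$\zeta=\frac{v(x-\tau,y)-v(x+\tau,y)}{2\tau}.$$
A change of variable gives $\int_\Omega v_x\zeta_x=0$. Denote by $\E(\cdot,\cdot)$ the bilinear form associated with $\E$, and let $e(x)=\E(v(x,\cdot),v(x-\tau,\cdot))$. Then
$$\int_\R\E(v,\zeta)\,dx=\frac1{2\tau}\int_\R\big(e(x)-e(x+\tau)\big)dx=\frac12\E(w).$$
Hence $\frac12\E(w)\leq\int_\Omega(cv_x+\Lambda f(v))\zeta$. Letting $\tau\to0$, we obtain
$$\frac12\E(w)+c\int_\Omega v_x^2\leq\Lambda\int_\omega F(w).$$
The second term is positive, so that $\Lambda>\Lambda_*$. $\Box$

\section{Existence of fronts in dimension 2}\label{sec:2d}

We now prove Theorem \ref{th:2d}. By Theorem \ref{th:flash}, it is enough to show that flashback occurs at any given speed $c>\max u$ when $\Lambda$ is large. Suppose on the contrary that (\ref{burner}) has solutions $(T,Y)$ with $b=1$ along a sequence $\Lambda\to+\infty$. We omit the index and pass freely to subsequences. A \emph{cell} is a set $(a,a+1)\times\omega$, and bounds on cells are uniform in $a$ and $\Lambda$. We set $\gamma=c-\max u$ and $Z=1-Y$.

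\subsection{Local estimates}

By Lemma \ref{lem:apriori}$(a)$, $R$ and $T$ are bounded in $L^1(\Omega)$. Since $d=2$, the elliptic estimates with $L^1$ data bound $T$ in $W^{1,r}$ on cells for every $r<2$. So $T$ is bounded in $L^p$, on cells and on their walls, for every finite $p$. The function $S=T/Q+DY$ satisfies
\begin{equation}\label{eqS}
-\Delta S=\partial_x\big((c-u)(T/Q-Z)\big)-hT/Q,\qquad\partial_nS=-qT/Q .
\end{equation}
It is therefore bounded in $W^{1,p}$ on cells for every finite $p$. In particular $S$ is bounded and equicontinuous in $\overline\Omega$, and $T\leq QS\leq C$. Testing (\ref{burner}) with $T$ and $Y$, multiplied by cut-off functions, we see that $T$ and $Y$ are bounded in $H^1$ on cells. By (\ref{eqS}), $S$ is then bounded in $H^2$ on cells.

Next, we claim that
\begin{equation}\label{seg}
f(T)Y\to0\qquad\mbox{uniformly in }\overline\Omega .
\end{equation}
Indeed, dilate the solutions by $\sqrt\Lambda$ around any sequence of points. They converge in $C^1_{loc}$ to a bounded pair such that $DQ\Delta Y\geq f(T)Y$, either in the plane, or in a half-plane with $\partial_nY=0$. A bounded subharmonic function in the plane is constant. Hence $f(T)Y=0$ in the limit, which proves (\ref{seg}).

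\subsection{The reaction zone is long and cold}

Since $R\geq\Lambda Y$ in the burner and $R$ is integrable, we have $Y(-\infty,\cdot)=0$. We can thus translate the solutions so that
$$Y\geq1/2\ \mbox{ for }x\geq0,\qquad\min Y(0,\cdot)=1/2 .$$
As $\theta=0$, it follows from (\ref{seg}) that $T\to0$ uniformly in $\{x\geq0\}$. The weak $H^1_{loc}$ limit of $T$ is a nonnegative super-solution of $\A_c$ which vanishes for $x>0$, so it vanishes identically. For any smooth function $\zeta(x)$ whose derivative has compact support, we have
\begin{equation}\label{tests}
\int_\Omega R\zeta\varphi=\int_\Omega T\varphi\big(\mu\zeta+(c-u)\zeta'-\zeta''\big),\qquad
\int_\Omega R\zeta=Q\int_\Omega Z\big((c-u)\zeta'-D\zeta''\big).
\end{equation}
Since $q<+\infty$, $\varphi$ is positive in $\overline\omega$. The first identity, with $\zeta$ compactly supported, then shows that $R\to0$ in $L^1_{loc}(\overline\Omega)$.

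The $L^1_{loc}$ limit $\overline Y$ of $Y$ is thus a bounded solution of $\B_c\overline Y=0$ with Neumann conditions. Testing with $\overline Y$ gives $\nabla\overline Y\in L^2(\Omega)$, so that $\overline Y_x(+\infty,\cdot)=0$. Lemma \ref{lem:mp}$(b)$ gives $\overline Y_x=0$, and so $\overline Y$ is constant. It is also the locally uniform limit of $S/D$, whence $\overline Y=1/2$. Since $R\to0$ locally, the edge of the burner must recede to $-\infty$.

Now take $\zeta$ nondecreasing in (\ref{tests}), with $\zeta=0$ for $x\leq0$ and $\zeta=1$ for $x\geq1$. The second identity gives $\int R\zeta\to Qc|\omega|/2$. By the first one, there is $\kappa>0$ such that
\begin{equation}\label{long}
\liminf\int_{\{x>X\}}T\geq\kappa\qquad\mbox{for every }X>0 .
\end{equation}

\subsection{Weighted estimates and end of the proof}

Let $\sigma<1/2$ be larger than the upper limit in (\ref{AR}), and let $C_1=\max(c-u)/(2\mu)$. Fix $\alpha>0$ such that
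\begin{equation}\label{alpha}
2\alpha\max(1,D)\leq\gamma,\qquad\sigma(1+C_1\alpha)<1/2 .
\end{equation}
Let $\rho(x)$ be smooth and nonnegative, with $\rho=0$ for $x\leq0$ and $\rho=e^{\alpha x}$ for $x\geq1$. We set
$$\|v\|^2=\int_{\{x>0\}}e^{\alpha x}\big(|\nabla v|^2+v^2\big),\qquad I_1=\int_\Omega\rho T_x^2,\qquad I_2=\int_\R\rho\,\E(T(x,\cdot))\,dx .$$
For each $\Lambda$, by (\ref{steep}) and Lemma \ref{lem:mp}, the functions $T$ and $Z$ are $O(e^{-\alpha x})$ at $+\infty$, and so are their derivatives up to order $2$. All the integrals below are therefore finite. By (\ref{long}) and the Cauchy--Schwarz inequality,
\begin{equation}\label{big}
\|T\|\to+\infty,\qquad\mbox{while}\qquad\|T\|^2\leq C(1+I_1+I_2).
\end{equation}

Testing $\A_cT=R$ with $\rho|v|$ gives, for any function $v$ of finite norm,
\begin{equation}\label{dual}
\int_\Omega\rho R|v|\leq C\|T\|\,\|v\| .
\end{equation}
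Testing $\B_cZ=R/Q$ with $\rho Z$ gives
$$\int_\Omega D\rho|\nabla Z|^2+\frac12\int_\Omega\big((c-u)\rho'-D\rho''\big)Z^2=\frac1Q\int_\Omega\rho RZ .$$
The cell $\{0<x<1\}$ contributes $O(1)$, here and below. By (\ref{alpha}), (\ref{big}) and (\ref{dual}), we deduce that $\|Z\|\leq C\|T\|$. We then apply the local $H^2$ estimate for (\ref{eqS}) to $S-D=T/Q-DZ$, and sum over the cells with the weight $e^{\alpha x}$. This yields
\begin{equation}\label{Sx}
\|S_x\|\leq C\|T\| .
\end{equation}
Testing $\A_cT=R$ with $\rho T$ gives
\begin{equation}\label{energy}
\int_\Omega\rho RT=I_1+I_2+\frac12\int_\Omega\big((c-u)\rho'-\rho''\big)T^2\leq I_1+(1+C_1\alpha)I_2+O(1).
\end{equation}

Finally, we test $\A_cT=R$ with $\rho T_x$. Let
$$G=\frac1D\int_0^Tf(s)\Big(S-\frac sQ\Big)ds .$$
For $x>0$ we have $RT_x=\Lambda G_x-\Lambda F(T)S_x/D$. An integration by parts leads to the momentum identity
\begin{equation}\label{momentum}
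\int_\Omega\Big((c-u)\rho-\frac{\rho'}2\Big)T_x^2+\frac12\int_\R\rho'\,\E(T(x,\cdot))\,dx=\Lambda\int_\Omega\rho'G+\frac\Lambda D\int_\Omega\rho F(T)S_x .
\end{equation}
In $\{x\geq0\}$ we have $Y\geq1/2$, $T\to0$ uniformly, and $0\leq G\leq F(T)(Y+T/(DQ))$. Hence, by (\ref{AR}) and for large $\Lambda$,
$$\Lambda G\leq\sigma RT,\qquad\Lambda F(T)\leq RT=o(1)R\qquad\mbox{in }\{x\geq0\}.$$
By (\ref{dual}) and (\ref{Sx}), the last term of (\ref{momentum}) is $o(\|T\|^2)$. Using (\ref{energy}) and (\ref{big}), we arrive at
$$(\gamma-\alpha)I_1+\alpha\Big(\frac12-\sigma(1+C_1\alpha)\Big)I_2\leq o(I_1+I_2).$$
Both coefficients on the left are positive by (\ref{alpha}), and $I_1+I_2\to+\infty$. This contradiction completes the proof of Theorem \ref{th:2d}. $\Box$

\end{document}
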